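\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Free holomorphic maps in the critical dimension]{The h-principle for free holomorphic maps of Stein manifolds in the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A holomorphic map of an $n$-dimensional manifold is $k$-free if its partial derivatives of orders $1,\dots,k$ are everywhere linearly independent. We prove the h-principle, with Runge approximation, for $k$-free maps of Stein manifolds into $\C^q$ in the smallest possible dimension $q=\binom{n+k}{k}-1$, for all $n$ and $k$. It is derived from an approximation theorem for the inequality $Pf\neq0$, where $P$ is a generic linear holomorphic differential operator of arbitrary order.
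\end{abstract}

\maketitle

\section*{Introduction}

Free maps are the higher order analogues of immersions, and their existence is one of the basic problems in Gromov's theory of partial differential relations \cite{G}. On Stein manifolds the classical tool for such problems is the elimination of singularities, by which Gromov and Eliashberg \cite{GE}, \cite[2.1.5]{G} proved the h-principle for holomorphic immersions in positive codimension. This method needs the forbidden jets to have complex codimension at least two. In the critical dimension they form a hypersurface, and the method does not apply.

The closest earlier results concern first order relations. They are the theorem of Gunning and Narasimhan \cite{GN} on immersions of open Riemann surfaces into $\C$, and Forstneri\v c's h-principles for submersions into $\C^m$, $m<n$ \cite{F1}, and for immersions of open Riemann surfaces into the Riemann sphere \cite{F4}. To our knowledge the h-principle for $k$-free holomorphic maps, $k\ge2$, has remained open in the critical dimension. We prove it here. We treat the basic h-principle with approximation, and make no claim about the parametric one.

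The determinant which expresses freeness is linear in each component of the map. Thus the problem reduces to one inequality $Pf\ne0$, with $P$ a linear operator of order $k$. The main step is to extend a solution of this inequality across a non-characteristic hypersurface $\Re z_1=0$. We first multiply $Pf$ by $\exp(e^{Mz_1})$, with $M$ large. Beyond the hypersurface, $P$ acts on slowly varying multiples of this factor almost as an operator of order zero, so that the zeros of $Pf$ can be removed there by approximating a logarithm. The local solutions are then glued by a $\db$-correction which is proportional in size to $Pf$.

In section 1 we state the h-principle. In section 2 we state the theorem on linear inequalities and deduce the h-principle from it. Section 3 contains the extension theorem, and section 4 completes the proof by an exhaustion argument. In section 5 the existence criterion is made explicit for surfaces.

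\section{Free holomorphic maps}

Throughout, $X$ is a Stein manifold of dimension $n\ge1$ with a Hermitian metric, and $k\geq1$ is an integer. ``Near $K$'' means on an open neighbourhood of $K$, and approximation on a compact set is uniform. Let $J\to X$ be the holomorphic vector bundle of $k$-jets of holomorphic functions modulo constants. Its rank is
\[
q=\binom{n+k}{k}-1,
\]
and topologically $J\cong\bigoplus_{j=1}^kS^jT^*X$. A function $f$ defines a section $j^kf$ of $J$, whose components in a chart are $\partial^\beta f$, $1\le|\beta|\le k$.

A holomorphic map $f=(f_1,\dots,f_N)$ is \emph{$k$-free} if the sections $j^kf_i$ span $J$ at every point; $2$-free maps are called \emph{free}. Necessarily $N\ge q$. In the critical dimension $N=q$ the condition says that $j^kf=(j^kf_1,\dots,j^kf_q)$ is a frame of $J$.

\begin{theorem}\label{main}
Let $\theta$ be a continuous frame of $J$. Let $K\subset X$ be a compact $\cO(X)$-convex set, possibly empty, and let $f$ be a holomorphic map to $\C^q$ with $j^kf=\theta$ near $K$. Then $f$ can be approximated on $K$ by $k$-free holomorphic maps $F:X\to\C^q$ such that $j^kF$ is homotopic to $\theta$ through frames.
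\end{theorem}

The proof occupies sections 2--4. We note two immediate consequences.

\begin{corollary}\label{exist}
(i) A $k$-free holomorphic map $X\to\C^q$ exists if and only if $\bigoplus_{j=1}^kS^jT^*X$ is topologically trivial. (ii) A $k$-free map to $\C^q$ defined near a compact convex set $K\subset\C^n$ can be approximated on $K$ by entire $k$-free maps.
\end{corollary}

\emph{Remark.} For $k=1$ the theorem concerns equidimensional immersions; see \cite[Problem 9.13.3]{F3}. Our proof is the same for all orders and uses no result on that case. The case $k\ge2$, which is our subject, does not reduce to $k=1$. An immersion into $\C^n$ followed by the Veronese map is $k$-free, but such maps are very special, and $k$-free maps exist on manifolds which are not parallelizable (section 5). Moreover, nearby submersions differ by a change of variables, and this is how they are glued in \cite{F1}. Nearby $k$-free maps are not related in this way.~$\square$

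\section{Linear differential inequalities}

\subsection{The approximation theorem}

Let $P$ be a linear holomorphic differential operator of order at most $k$ acting on functions. Locally $P=\sum_{|\beta|\le k}a_\beta\partial^\beta$, and its symbol is
\[
\sigma(x,\xi)=\sum_{|\beta|=k}a_\beta(x)\xi^\beta .
\]
At a point where $\partial_\xi\sigma=0$, the covector $\partial_x\sigma$ does not depend on the chart. Hence
\[
Y_P=\{(x,\xi)\in T^*X:\ \xi\ne0,\ \ \partial_\xi\sigma=0,\ \ \partial^2_\xi\sigma\,(\partial_x\sigma,\partial_x\sigma)=0\}
\]
is a well defined conic analytic set. If $\dim Y_P<n$ over an open set, then $\sigma(x,\cdot)\not\equiv0$ for all $x$ in that set.

By a \emph{solution} we mean a pair $(f,g)$ of holomorphic functions with
\[
Pf=e^g .
\]
To approximate a solution is to approximate both $f$ and $g$.

\begin{theorem}\label{scalar}
Let $K\subset X$ be compact and $\cO(X)$-convex, and assume that $\dim Y_P<n$ over $X\setminus K$. Then every solution near $K$ can be approximated on $K$ by solutions on $X$.
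\end{theorem}

We prove this in section 4. The hypothesis holds, for example, if all characteristics of $P$ are simple, since $Y_P$ is then empty. We now show that it is generic for the operators that we need.

\subsection{General position}

Let $\Omega\Subset X$ be open, let $\theta=(\theta_1,\dots,\theta_q)$ be a holomorphic frame of $J$ near $\overline\Omega$, and fix an index $m$. Choose a finite-dimensional space $\mathcal V\subset\cO(X)$ which generates the $(k+1)$-jets at all points near $\overline\Omega$. For small $\varphi=(\varphi_i)_{i\ne m}\in\mathcal V^{q-1}$ replace $\theta_i$ by $\theta_i+j^k\varphi_i$ for all $i\neq m$. Let $P_\varphi u$ be the coefficient of $\theta_m$ in the expansion of $j^ku$ in the new frame.

\begin{lemma}\label{generic}
For almost every small $\varphi$ there is a finite set $Z\subset\Omega$ such that $\dim Y_{P_\varphi}<n$ over $\Omega\setminus Z$.
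\end{lemma}

\emph{Proof.} We regard $P_\varphi$ as a section of $J^*$. For fixed $x$, the map $\varphi\mapsto P_\varphi(x)$ is a submersion into the affine hyperplane $\{P(\theta_m)=1\}\subset J_x^*$. If $k=1$, then $P_\varphi$ is a vector field without zeros, and $Y_{P_\varphi}$ is empty. If $n=1$, the leading coefficient of a generic $P_\varphi$ has finitely many zeros in $\Omega$, and we take them for $Z$.

Let $n,k\ge2$. Fix $(x,\xi)$ with $\xi\neq0$, and coordinates $z$ centred at $x$. We claim that the parameters $\varphi$ with $(x,\xi)\in Y_{P_\varphi}$ have codimension at least $n+1$. The equation $\partial_\xi\sigma(x,\xi)=0$ defines a linear subspace of $J^*_x$ of codimension $n$, and the further equation $\partial_\xi^2\sigma(x,\xi)=0$ defines a smaller one. It therefore suffices to consider a parameter with $\partial_\xi\sigma=0$, $\partial^2_\xi\sigma\ne0$, and to show that $\partial_x\sigma$ can be varied arbitrarily while $P_\varphi(x)$ stays fixed.

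Denote the operator and the frame at this parameter by $P$ and $\theta$. Let $e\in J_x$ be the jet of $(\xi\cdot z)^k/k!$. Since $P(e)=\sigma(x,\xi)=0$, we have $e=\sum_{i\ne m}c_i\theta_i(x)$, where some $c_i\ne0$. Add to $\varphi_i$ a function whose $(k+1)$-jet at $x$ is a homogeneous polynomial $p_i$ of degree $k+1$. This does not change $P(x)$. Differentiating the identities $P(\theta_i)=\delta_{im}$, we see that $\partial_{x_j}\sigma=(\partial_jP)(e)$ changes by
\[
-\sigma(x,\partial)\,\partial_jp,\qquad p=\sum c_ip_i .
\]
Here $p$ is arbitrary. For $p=(\mu\cdot z)^{k+1}/(k+1)!$ the change of $\partial_x\sigma$ is $-\sigma(x,\mu)\mu$, and these covectors span $T_x^*X$. The claim follows.

Thus the analytic set $\{(\varphi,x,\xi):(x,\xi)\in Y_{P_\varphi}\}$ has dimension at most $\dim\mathcal V^{q-1}+n-1$. Its fibre over almost every $\varphi$ has dimension less than $n$.~$\square$

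\subsection{Proof of Theorem \ref{main}}

As in \cite{GE}, we change one component at a time. It is enough to prove the following for every compact $\cO(X)$-convex set $L\supset K$.

\smallskip
$(*)$ \emph{There is a $k$-free map $F$ near $L$, arbitrarily close to $f$ on $K$, and a homotopy of frames on $X$, arbitrarily small on $K$, from $\theta$ to a frame equal to $j^kF$ near $L$.}
\smallskip

\noindent Indeed, apply $(*)$ along an exhaustion of $X$ with rapidly decreasing errors. Then the maps converge to a $k$-free map, and the concatenated homotopies converge to a homotopy of frames.

By the Oka--Grauert principle with approximation \cite[Ch.~5]{F3}, applied to the frame bundle of $J$, we can deform $\theta$ to a holomorphic frame by a homotopy which is arbitrarily small on a fixed neighbourhood of $K$. Suppose inductively that we have a holomorphic frame $\theta$ near $L$ which is close to $j^kf$ on a neighbourhood of $K$, and that $\theta_i=j^kF_i$ for $i<m$.

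Choose a small Stein neighbourhood $\Omega$ of $L$, and perturb the frame as in Lemma \ref{generic}. The inductive hypotheses are preserved. For the resulting operator $P$ the function $Pf_m$ is close to $1$ near a compact $\cO(X)$-convex neighbourhood $K'\subset\Omega$ of $K$. Hence $Pf_m=e^g$ there, with $g$ small. At each point of $Z\setminus K'$ there is a germ of a solution, because $P$ has no zeros as a section of $J^*$. Theorem \ref{scalar}, applied to $K'\cup Z\subset\Omega$, gives a solution $(F_m,G)$ on $\Omega$ which approximates $(f_m,g)$ on $K'$. Write
\[
j^kF_m=e^G\theta_m+\sum_{i\ne m}b_i\theta_i .
\]
Replacing $\theta_m$ by $e^{tG}\theta_m+t\sum_{i\ne m} b_i\theta_i$, $0\le t\le1$, gives a homotopy of frames which is small on a neighbourhood of $K$. This completes the inductive step.

After $q$ steps the frame equals $j^kF$ near $L$. We extend the homotopy to $X$ by multiplying its time parameter by a cut-off function, and obtain $(*)$.~$\square$

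\section{The Extension Theorem}

Let $D\subset X$ be compact. Let $W\Subset X$ be open, with holomorphic coordinates $z=(z_1,z')$ near $\overline W$. We call $W$ a \emph{cap chart} for $D$ if $\Re z_1<0$ on $D\cap\partial W$ and
\[
\sigma(x,dz_1)\ne0\quad\text{on the compact set}\quad \Gamma=D\cap W\cap\{\Re z_1\ge0\}.
\]
For $t\ge0$ put $D_t=D\setminus(W\cap\{\Re z_1>t\})$.

\begin{theorem}\label{cap}
Let $D$ be $\cO(X)$-convex, and let $W$ be a cap chart for $D$. Then every solution near $D_0$ can be approximated on $D_0$ by solutions near $D$.
\end{theorem}

No relation between $P$ and the boundary of $D$ is assumed. We shall use two classical facts.

\smallskip
(A) If $\Omega'\Subset\Omega\Subset X$ and $\Omega$ is Stein, then for every bounded smooth $\db$-closed $(0,1)$-form $\eta$ on $\Omega$ there is a function $w$ on $\Omega'$ with $\db w=\eta$ and $\sup|w|\le C\sup|\eta|$. Here $C$ depends only on $\Omega$ and $\Omega'$. This follows from the $L^2$ estimates of \cite{H1} and interior regularity.

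\smallskip
(B) Fix a compact neighbourhood $\Gamma^+\subset W$ of $\Gamma$ on which $\sigma(x,dz_1)\neq0$. There are $\Lambda,r_0,C>0$ with the following property. Put
\[
\Delta(y,r)=\{|z_1-y_1|<r,\ \ |z_i-y_i|<\Lambda r\ \text{ for }i>1\}.
\]
If $r\le r_0$, $\Delta(y,r)\subset\Gamma^+$, and $\phi$ is bounded and holomorphic on $\Delta(y,r)$, then $Pu=\phi$ has a unique holomorphic solution on $\Delta(y,r/2)$ which vanishes to order $k$ on $\{z_1=y_1\}$. It satisfies $\sup|u|\le C\sup|\phi|$. This is the Cauchy--Kovalevskaya theorem in the form of \cite[Theorem 9.4.5]{H2}.

\smallskip
In the rest of this section $M\to+\infty$. The estimates $O(\cdot)$ and $o(\cdot)$ are uniform in the point and in the indices $i,j$.

\begin{lemma}\label{glue}
Let $\Omega'\Subset\Omega\Subset X$ with $\Omega$ Stein, and let $a>kb>0$. Suppose that for every large $M$ we are given $\lambda\in\cO(\Omega)$, a finite open cover $(V_i)$ of $\Omega$ with a subordinate partition of unity $(\chi_i)$, and solutions $(f_i,g_i)$ on $V_i$, such that:

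(i) $\sum|d\chi_i|=O(M)$, and every $x\in\Omega'$ is \emph{deep} in some $V_i$, that is, $V_i$ contains the ball of radius $\epsilon_0/M$ about $x$, where $\epsilon_0>0$ is fixed;

(ii) $\lambda=O(e^{bM})$, and $g_i-\lambda=O(1)$ on $V_i$;

(iii) $f_i-f_j=O(e^{-aM})\,e^\lambda$ and $|g_i-g_j|\le1$ on $V_i\cap V_j$.

\noindent Then for large $M$ there is a solution $(F,G)$ on $\Omega'$ such that $F-f_i=o(1)e^\lambda$ and $G-g_i=o(1)$ at the points of $\Omega'$ which are deep in $V_i$.
\end{lemma}

\emph{Proof.} Put $\hat F=\sum\chi_jf_j$. By (i) and (iii), the closed form $\eta=e^{-\lambda}\db\hat F$ is $O(Me^{-aM})$. Solve $\db w=\eta$ by (A) on a fixed neighbourhood of $\overline{\Omega'}$. Then $F=\hat F-e^\lambda w$ is holomorphic. On $V_i$ we have $F=f_i+e^\lambda w_i$, where $w_i$ is holomorphic and $O(Me^{-aM})$.

Let $x\in\Omega'$ be deep in $V_i$. By (ii), $\lambda$ varies by $O(1)$ on the ball of radius $e^{-bM}$ about $x$. Cauchy's estimates on this ball give
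\[
P(e^\lambda w_i)(x)=O(Me^{(kb-a)M})\,e^{\lambda(x)}=o(1)\,e^{g_i(x)} .
\]
Thus $PF=e^{g_i}(1+o(1))$ at $x$, and near $x$ we put $G=g_i+\log(e^{-g_i}PF)$, with the principal branch. These local logarithms of $PF$ agree, because $|g_i-g_j|\le1$.~$\square$

\smallskip
The next proposition extends a solution by an amount which does not depend on the solution.

\begin{proposition}\label{step}
In the setting of Theorem \ref{cap} there are $d_0,\kappa'>0$ such that, for all $t\ge0$ and $0<d\le d_0$, every solution near $D_{t+d}$ can be approximated on $D_t$ by solutions near $D_{t+(1+\kappa')d}$.
\end{proposition}

This implies Theorem \ref{cap}. A solution near $D_0$ is defined near $D_d$ for some $d>0$. Finitely many applications with $t=0$ bring us to $D_{d_0}$. Finitely many more, with $d=d_0$ and $t=0,\kappa'd_0,2\kappa'd_0,\dots$, bring us to $D$.

We turn to the proof of the proposition. Put
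\[
\delta=\frac d{14k+5},\qquad c=14k\delta,\qquad \kappa=\frac1{70k},\qquad \kappa'=\frac{\kappa}{2(14k+5)} .
\]
Choose $d_0$ so small that $20c\le r_0$ and $\Delta(x,31c)\subset\Gamma^+$ for all $x\in\Gamma$ whenever $d\le d_0$. Replace $z_1$ by $z_1-t-c$. Let $s=\Re z_1$ on $W$, and $s=-\infty$ outside $W$. We are given a solution $(f,g)$ near $D\cap\{s\le5\delta\}$. We must approximate it on $D\cap\{s\le-c\}$ by solutions near $D\cap\{s\le(5+\kappa/2)\delta\}$.

The function $\max(s,-c)$ is continuous and plurisubharmonic near $D$. Since $D$ has a basis of Stein Runge neighbourhoods, it follows that $D\cap\{s\le5\delta\}$ is $\cO(X)$-convex. By the Oka--Weil theorem we may therefore assume that $f\in\cO(X)$. Put $h=Pf$. This function equals $e^g$ near $D\cap\{s\le5\delta\}$, but it may have zeros elsewhere.

Choose a Stein neighbourhood $\Omega\Subset X$ of $D$ so small that $s$ is less than $-c$ near $\overline\Omega\cap\partial W$, that $g$ is defined and bounded on $\Omega\cap\{s\le5\delta\}$, and that $\Delta(x,30c)\subset\Gamma^+$ for $x\in\Omega\cap\{s\ge-c\}$. We shall shrink $\Omega$ finitely many times, independently of $M$. Put
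\[
\omega=e^{Mz_1},\qquad T=e^{\delta M}.
\]
For $j\in\mathbb Z$ consider the strip
\[
S_j=\Omega\cap\{-c<s<(5+\kappa)\delta,\ \ -1<M\Im z_1-2\pi j<2\pi+1\}.
\]
Only consecutive strips meet, and
\begin{equation}\label{hill}
\Re\omega\ge|\omega|/2\quad\text{on }S_j\cap S_{j+1}.
\end{equation}

We first multiply $h$ by $e^\omega$, separately on each strip.

\begin{lemma}\label{uj}
There are $u_j\in\cO(S_j)$ such that $P(f+u_j)=he^\omega$ and
\[
u_j=O(T^{-7k})\ \text{ on }S_j\cap\{s<-4c/5\},\qquad u_j-u_{j+1}=O(T^{-7k})\ \text{ on }S_j\cap S_{j+1}.
\]
\end{lemma}

\emph{Proof.} Let $\tau_j=-c+2\pi ij/M$. For $x=(x_1,x')\in S_j$ put $y=(\tau_j,x')$; then $x\in\Delta(y,2c)$ for large $M$. By (B), the equation $Pu=h(e^\omega-1)$ has a solution on $\Delta(y,10c)$ with zero Cauchy data on $\{z_1=\tau_j\}$. If two of these polydiscs intersect, their intersection is convex and meets that hyperplane. By uniqueness the solutions patch to a function $u_j$ on the union of the polydiscs.

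Where $s<-c/2$, the right-hand side is $O(e^{-cM/2})=O(T^{-7k})$. Applying (B) with $r=c/2$, we find that $u_j=O(T^{-7k})$ on the part $|z_1-\tau_j|<c/4$ of its domain. This gives the first estimate.

Let $x\in S_j\cap S_{j+1}$, with $y$ as above. The difference $u=u_j-u_{j+1}$ satisfies $Pu=0$ on $\Delta(y,9c)$, and it is $O(T^{-7k})$ where $|z_1-\tau_j|<c/5$. Let $u^0$ be its Taylor polynomial of degree $k-1$ in $z_1-\tau_j$. By Cauchy's estimates, $u^0$ and $Pu^0$ are $O(T^{-7k})$ on $\Delta(y,8c)$. Now (B), applied to $u-u^0$, gives $u=O(T^{-7k})$ on $\Delta(y,4c)$, which contains $x$.~$\square$

\smallskip
Next we remove the zeros of $he^\omega$.

\begin{lemma}\label{v}
On $\Omega\cap\{2\delta<s<(5+\kappa)\delta\}$ there are holomorphic functions $v$ and $\gamma'$ such that
\begin{equation}\label{unit}
he^\omega+Pv=e^{\omega+\gamma'}(1+o(1)),\qquad\gamma'=O(T^{1/5}).
\end{equation}
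On the part $2\delta<s<3\delta$ they satisfy $v=O(T^{-7k})e^\omega$ and $\gamma'=g+o(1)$.
\end{lemma}

\emph{Proof.} We work on the polydiscs of radius $1/M$ about the points of $\Omega\cap\{s>\delta\}$. There $|\omega|\ge T/e$. The operator $e^{-\omega}Pe^\omega$ is obtained from $P$ by substituting $\partial_1+M\omega$ for $\partial_1$. Hence
\[
e^{-\omega}Pe^\omega=p\,(1+R),\qquad R=\sum_{1\le|\beta|\le k}r_\beta\partial^\beta,
\]
where
\[
p=\sigma(x,dz_1)(M\omega)^k(1+O(T^{-1})),\qquad r_\beta=O\big((MT)^{-|\beta|}\big).
\]

We invert $1+R$ by a long truncation of the Neumann series, as is usual in analytic WKB theory. Let $m=\lfloor T^{1/2}\rfloor$, and put
\[
A=\sum_{l=0}^{m-1}(-R)^l(h/p).
\]
On each of our polydiscs $|p|$ varies by a bounded factor. Decrease the radius in $m$ steps of size $1/(2Mm)$. By Cauchy's estimates, the norm of $R$ at each step is $O(m/T)=O(T^{-1/2})$. Since $p(1+R)A=h-p(-R)^m(h/p)$, we obtain on $\Omega\cap\{s>\delta\}$
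\begin{equation}\label{wkb}
pA=h+o(1),\qquad P(e^\omega A)=e^\omega\big(h+O(e^{-\sqrt T})\big).
\end{equation}
In particular $pA=e^\gamma$ on $\Omega\cap\{\delta<s<5\delta\}$, with $\gamma=g+o(1)$ holomorphic.

Let $\chi$ be a fixed cut-off function of $s$, equal to $1$ for $s\le(5-\kappa)\delta$ and to $0$ near $s\ge5\delta$. The form $\gamma\omega^{-7k}\db\chi$ extends by zero to a closed form on $\Omega$ of size $O(T^{-7k(5-\kappa)})$. After shrinking $\Omega$ it equals $\db w$, where $w$ obeys the same bound. The function
\[
\gamma'=\chi\gamma-\omega^{7k}w
\]
is holomorphic on $\Omega\cap\{s>\delta\}$. For $s<3\delta$ we have $\gamma'-\gamma=O(T^{-7k})$. For $s<(5+\kappa)\delta+1/M$ we have $\gamma'=O(T^{14k\kappa})=O(T^{1/5})$. Put
\[
v=e^\omega\big(e^{\gamma'}/p-A\big).
\]
For $s<3\delta$ this equals $e^\omega(e^{\gamma'}-e^\gamma)/p$, which proves the last assertion of the lemma.

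Shrink $\Omega$ again. On a polydisc of radius $T^{-1/4}$ about a point of $\Omega\cap\{2\delta<s<(5+\kappa)\delta\}$, the modulus of $e^{\gamma'}/p$ varies by a bounded factor. Therefore $R(e^{\gamma'}/p)=O(T^{-3/4})e^{\gamma'}/p$. Together with \eqref{wkb} this gives
\[
he^\omega+Pv=e^{\omega+\gamma'}\big(1+O(T^{-3/4})+O(e^{-\sqrt T})e^{-\gamma'}\big).
\]
The last term is $o(1)$, because $\gamma'=O(T^{1/5})$.~$\square$

\smallskip
We can now finish the proof of Proposition \ref{step}. The set $\Omega^*=\Omega\cap\{s<(5+\kappa)\delta\}$ is Stein. Cover it by the following open sets, each of which carries the solution written next to it:
\[
\begin{array}{ll}
V=\Omega\cap\{s<-4c/5\}, & (f,\ g);\\[2pt]
V_j^-=S_j\cap\{s<3\delta\}, & (f+u_j,\ g+\omega);\\[2pt]
V_j^+=S_j\cap\{s>2\delta\},\qquad & (f+u_j+v,\ \gamma'+\omega+o(1)).
\end{array}
\]
In the last line $o(1)$ stands for the principal logarithm of the factor $1+o(1)$ in \eqref{unit}. Condition (i) of Lemma \ref{glue} holds for a partition of unity made of products of functions of $s$ and of $M\Im z_1$.

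Let $\psi_0,\psi_1$ be fixed functions of $s$ which pass from $0$ to $1$ inside the intervals $(-c,-4c/5)$ and $(2\delta,3\delta)$ respectively. The form $\db(\psi_0\omega+\psi_1\gamma')$ is $O(1)$, and it extends by zero from $\Omega^*$ to $\Omega$. By (A), after one more shrinking of $\Omega$, there is $\lambda\in\cO(\Omega^*)$ with
\[
\lambda=\psi_0\omega+\psi_1\gamma'+O(1).
\]
Thus $\lambda$ equals $0$ on $V$, $\omega$ on $V_j^-$, and $\omega+\gamma'$ on $V_j^+$, up to bounded terms. This gives condition (ii) with $b=6\delta$.

The modulus of $e^\lambda$ is bounded below on $V$. By \eqref{hill} it is also bounded below on $S_j\cap S_{j+1}$; note that for $s>2\delta$ the term $\Re\omega\ge T^2/2$ dominates $\gamma'$. Hence Lemmas \ref{uj} and \ref{v} show that $f_i-f_j=O(T^{-7k})e^\lambda$ on all overlaps of the cover. The logarithms differ there by $o(1)$. This is condition (iii) with $a=7k\delta>kb$.

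Lemma \ref{glue} now gives a solution $(F,G)$ near $D\cap\{s\le(5+\kappa/2)\delta\}$. The points of $D\cap\{s\le-c\}$ are deep in $V$, where $\lambda=O(1)$. So $(F,G)\to(f,g)$ on this set as $M\to\infty$. Proposition \ref{step} and Theorem \ref{cap} are proved.

\section{Exhaustion by caps}

We prove Theorem \ref{scalar} by the method of bumps (see \cite{HL}, \cite{F1}). The level sets of an exhaustion function will in general have characteristic points. The following lemma shows that these points, too, lie in non-characteristic caps.

\begin{lemma}\label{tilt}
Let $\rho$ be smooth and strictly plurisubharmonic near $x_0$, with $\partial\rho(x_0)\ne0$ and $(x_0,\partial\rho(x_0))\notin Y_P$. Then there are $\eta>0$ and an arbitrarily small chart $W\ni x_0$, with $\Re z_1(x_0)>0$, which is a cap chart for every compact set $D$ such that $\rho\le\rho(x_0)+\eta$ on $D\cap\overline W$.
\end{lemma}

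\emph{Proof.} Take coordinates $x$ centred at $x_0$, and let $\ell_0$ be the Levi polynomial of $\rho$, so that $d\ell_0(0)=\xi:=2\partial\rho(x_0)$. On a small closed ball $\overline W$ we have
\begin{equation}\label{levi}
\rho-\rho(x_0)\ge\Re\ell_0+\mu|x|^2,\qquad\mu>0,
\end{equation}
and $\ell_0$ is part of a coordinate system near $\overline W$. Both properties persist under a small change of the quadratic part of $\ell_0$. We shall find $\ell$ close to $\ell_0$, with $\ell(0)=0$, such that the set
\[
\Gamma=\{x\in\overline W:\ \rho(x)\le\rho(x_0),\ \Re\ell(x)\ge0\}
\]
lies in $W$ and $\sigma(x,d\ell)\ne0$ on $\Gamma$. By compactness, $z_1=\ell+\eta$ then has the required properties for small $\eta$.

Put $\sigma_0(x)=\sigma(x,d\ell_0(x))$. If $\sigma_0(0)\ne0$, take $\ell=\ell_0$; then $\Gamma=\{0\}$. Otherwise take $\ell=\ell_0+\varepsilon\sigma_0$ with a small complex $\varepsilon\neq0$, and expand
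\[
\sigma(x,d\ell)=\sigma_0(x)+\varepsilon\sigma_1(x)+\varepsilon^2\sigma_2(x)+\cdots .
\]
By \eqref{levi}, $\Re(\varepsilon\sigma_0)\ge\mu|x|^2$ on $\Gamma$. Hence $|x|=O(|\varepsilon|)$ on $\Gamma$, and $\Gamma\subset W$. Let $\alpha=\partial_x\sigma(0,\xi)$ and $\beta=\partial_\xi\sigma(0,\xi)$.

If $\beta\ne0$, then $\sigma_1(0)=\alpha\cdot\beta+\ell_0''(\beta,\beta)$, and we arrange beforehand that this number is not zero. Choose the argument of $\varepsilon$ so that $\varepsilon^2\sigma_1(0)>0$. Then on $\Gamma$
\[
\Re\big(\varepsilon\,\sigma(x,d\ell)\big)\ge|\varepsilon|^2|\sigma_1(0)|-O(|\varepsilon|^3)>0 .
\]

If $\beta=0$, then $\sigma_1(0)=0$, and $\sigma_2(0)=\frac12\partial_\xi^2\sigma(\alpha,\alpha)\ne0$ because $(x_0,\xi)\notin Y_P$. Choose the argument of $\varepsilon$ so that $\varepsilon^3\sigma_2(0)>0$. Then on $\Gamma$
\[
\Re\big(\varepsilon\,\sigma(x,d\ell)\big)\ge\mu|x|^2-C|\varepsilon|^2|x|+|\varepsilon|^3|\sigma_2(0)|-O(|\varepsilon|^4).
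\]
The sum of the first two terms is at least $-C^2|\varepsilon|^4/4\mu$, so the right-hand side is positive for small $\varepsilon$.~$\square$

\begin{proposition}\label{noncrit}
Let $\rho$ be smooth and strictly plurisubharmonic on an open subset of $X$, with $\{\rho\le b\}$ compact. Suppose that $d\rho\ne0$ and $\dim Y_P<n$ near $\{a\le\rho\le b\}$. Then every solution near $\{\rho\le a\}$ can be approximated on that set by solutions near $\{\rho\le b\}$.
\end{proposition}

\emph{Proof.} Replace $X$ by a small Stein neighbourhood of $\{\rho\le b\}$. Compact sublevel sets of plurisubharmonic functions on $X$ are then $\cO(X)$-convex. Increasing $a$ and $b$ slightly, we reduce to approximation on a compact set $K\subset\{\rho<a\}$. Over the shell $\{a\le\rho\le b\}$ the set $Y_P$ has real codimension greater than $2n$ in $T^*X$. So we may add to $\rho$ the real part of a small generic holomorphic function, and assume that $\partial\rho$ avoids $Y_P$ on the shell.

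Fix $r\in[a,b]$. By Lemma \ref{tilt} there are charts $W_1,\dots,W_N$, disjoint from $K$, which are cap charts for $\{\rho\le r+\eta\}$ and whose parts $W_i\cap\{\Re z_1>0\}$ cover $\{\rho=r\}$. Choose smooth functions $\chi_i\ge0$ with compact supports in these parts, such that $\sum\chi_i\le1$, with equality near $\{\rho=r\}$. For small $\eta'>0$ the sets
\[
D^i=\{\rho-2\eta'(\chi_1+\dots+\chi_i)\le r-\eta'\},\qquad 0\le i\le N,
\]
are compact and $\cO(X)$-convex. They increase from $\{\rho\le r-\eta'\}\supset K$ to $\{\rho\le r+\eta'\}$. The chart $W_i$ is a cap chart for $D^i$, and $K\subset(D^i)_0\subset D^{i-1}$.

Applying Theorem \ref{cap} $N$ times, we approximate on $K$ any solution near $D^0$ by solutions near $D^N$. The number $\eta'$ does not depend on the solution, and finitely many of the intervals $(r-\eta',r+\eta')$ cover $[a,b]$.~$\square$

\smallskip
To cross a critical level we need a form of Gromov's convex integration \cite[2.4]{G}. Below, $P$ acts on smooth functions through the derivatives $\partial/\partial z_i$.

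\begin{lemma}\label{disc}
Let $E\subset\R^n\subset\C^n$ be a compact disc in a chart, with $\sigma(x,\cdot)\not\equiv0$ for $x\in E$. Let $K_0$ be compact. Let $\varphi$ and $g$ be smooth functions, with $\varphi$ $\db$-flat along $E$, and suppose that $P\varphi=e^g$ on $E$ near $K_0$. Then $\varphi$ and $g$ can be changed outside a neighbourhood of $K_0$ so that $\varphi$ remains $\db$-flat along $E$ and $P\varphi=e^g$ on all of $E$.
\end{lemma}

\emph{Proof.} Write $e^g-P\varphi=\sum_{i=1}^Nb_i$ on $E$. Here $b_i$ is a smooth function with compact support in a small ball $B_i\subset\R^n$, the closure of $B_i$ misses $K_0$, and $\sigma(x,\xi_i)\neq0$ on $B_i$ for some real covector $\xi_i$. We remove the terms one at a time.

Let $\chi:\R^n\to[0,1/2]$ be smooth, with compact support in $B_1$, and equal to $1/2$ on the support of $b_1$. Put
\[
H(x,\vartheta)=e^g\exp\big(-2b_1e^{-g}e^{i\vartheta}\big)\big(1+\chi e^{-i\vartheta}\big).
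\]
This function has a smooth logarithm which is periodic in $\vartheta$ and equals $g$ outside the support of $\chi$. Its mean value in $\vartheta$ is $e^g-b_1$. Let $\Phi$ be the periodic function with mean zero for which
\[
\sigma(x,\xi_1)\,\partial_\vartheta^k\Phi=H-e^g+b_1 .
\]
Add to $\varphi$ a $\db$-flat extension of $M^{-k}\Phi(x,M\xi_1\cdot x)$ from $\R^n$, supported away from $K_0$. For the new function we have on $E$
\[
P\varphi+\sum_{i>1}b_i=H(x,M\xi_1\cdot x)+O(1/M).
\]
For large $M$ the right-hand side has a smooth logarithm which equals $g$ outside the support of $\chi$. We take it for the new $g$ and continue with $b_2$.~$\square$

\smallskip
\emph{Proof of Theorem \ref{scalar}.} Choose a strictly plurisubharmonic Morse exhaustion $\rho$ such that $\rho<0$ on $K$, the value $0$ is regular, and the given solution is defined near $\{\rho\le0\}$. We may assume that the critical values are distinct and that the critical points have the quadratic normal form of \cite[\S6]{F1}. It suffices to pass, with approximation, from each regular sublevel set to the next one in a sequence exhausting $X$. The solutions will then converge on $X$.

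Intervals without critical values are handled by Proposition \ref{noncrit}. At a critical point of index zero a new component appears. We choose any germ of a solution at this point, and treat the other components by the same proposition.

Consider a critical point of positive index, and shift $\rho$ so that the critical value is $0$. By \cite[Lemma 6.7]{F1} there are arbitrarily small numbers $0<r_1<r_2$, a disc $E\subset\R^n$ in a chart at the critical point, and a strictly plurisubharmonic function $\tau$ on $\{\rho<3r_2\}$, such that
\begin{gather*}
\{\rho\le-r_2\}\cup E\subset\{\tau\le0\}\subset\{\rho\le-r_1\}\cup E,\\
\{\rho\le r_2\}\subset\{\tau\le2r_2\}\Subset\{\rho<3r_2\},
\end{gather*}
and $\tau$ has no critical values in $(0,2r_2]$. We take $r_2$ so small that $E$ misses $K$ and the set on which we have to approximate lies in $\{\rho\le-r_2\}$.

By Proposition \ref{noncrit} we may assume that the solution is defined near $\{\rho\le-r_1\}$. Put $S=\{\tau\le0\}$ and $K_0=S\cap\{\rho\le-r_1\}$. Both sets are holomorphically convex in $\{\rho<3r_2\}$, and $S\setminus K_0$ is an open disc in $E$. Extend the solution from a neighbourhood of $K_0$ to a pair of smooth functions $(\varphi,g)$, with $\varphi$ $\db$-flat along $E$. By Lemma \ref{disc} we may assume that $P\varphi=e^g$ on $S$.

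We now use the Mergelyan theorem \cite[Theorem 3.2]{F2}, \cite[\S3.8]{F3}. It states that if $K_0\subset S$ are compact and holomorphically convex and $S\setminus K_0$ is a smooth totally real submanifold, then a smooth function which is holomorphic near $K_0$ and $\db$-flat along $S\setminus K_0$ can be approximated on $S$, together with its derivatives up to order $k$, by functions $F$ holomorphic near $S$. For a good approximation $e^{-g}PF$ is close to $1$ near $S$. So $PF$ has a holomorphic logarithm close to $g$, and we obtain a solution near $\{\tau\le r\}$ for some $r>0$. Proposition \ref{noncrit}, applied to $\tau$, extends it with approximation to a neighbourhood of $\{\tau\le2r_2\}$. This set contains $\{\rho\le r_2\}$, so the critical level has been crossed.~$\square$

\section{The case of surfaces}

For $n=2$ the critical dimension is $q=k(k+3)/2$. A Stein surface has the homotopy type of a CW complex of dimension at most two. Hence a complex vector bundle on it is trivial if and only if its first Chern class vanishes. Since $c_1(S^jTX)=\binom{j+1}{2}c_1(X)$, Corollary \ref{exist} takes the following form.

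\begin{proposition}
A Stein surface $X$ admits a $k$-free holomorphic map to $\C^{k(k+3)/2}$ if and only if $\binom{k+2}{3}c_1(X)=0$ in $H^2(X,\mathbb Z)$. In particular, it admits a free holomorphic map to $\C^5$ if and only if $4c_1(X)=0$.
\end{proposition}

Let $X$ be the complement of a smooth curve of degree $d$ in $\mathbb{CP}^2$. The hyperplane class has order $d$ in $H^2(X,\mathbb Z)$, and $c_1(X)$ is three times this class. Thus $X$ admits a free holomorphic map to $\C^5$ exactly when $d$ divides $12$. For $d=1,2$ such a map is given by the Veronese embedding. For $d=4,6,12$ we obtain free maps of surfaces which are not parallelizable, and which therefore admit no immersion into $\C^2$.

\end{document}
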